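\documentclass[12pt,reqno]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\def\RR{\mathbb R}\def\TT{\mathbb T}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cE{\mathcal E}
\def\cG{\mathcal G}\def\cI{\mathcal I}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\cR{\mathcal R}\def\cU{\mathcal U}\def\cX{\mathcal X}
\let\eps\varepsilon \let\pa\partial \let\vt\vartheta \let\wt\widetilde
\def\be{\begin{equation}}\def\ee{\end{equation}}
\def\rmm{{\rm m}}\def\rc{{\rm c}}\def\ini{{\rm in}}\def\app{{\rm app}}\def\eq{{\rm eq}}
\def\re{\operatorname{Re}}\def\im{\operatorname{Im}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}

\title{Kinetic magnetohydrodynamics from the Vlasov--Maxwell system:\\ existence, error bounds and time of validity}
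\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kinetic magnetohydrodynamics, also called the guiding-center plasma model, is the standard long-wavelength description of a magnetized collisionless plasma. We derive it from the three-dimensional multi-species Vlasov--Maxwell system as the gyro-radius $\eps$ tends to zero. The strong magnetic field is generated and deformed by the plasma, and no symmetry or smallness is assumed. For gyrotropic data that are analytic up to a velocity cut-off, we solve the limit model locally in time and construct an approximate solution of the Vlasov--Maxwell system with exponentially small residual. Exact solutions that start within $e^{-a/\eps}$ of it follow the expansion to all orders, on the local existence interval, as long as $\gamma_*t<a$. Here $\gamma_*$ is the largest growth rate of the local kinetic dispersion relation. We show that this threshold is sharp, and that the limit can fail for arbitrarily weak temperature anisotropy.
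\end{abstract}

\bigskip
{\bf AMS subject classification:} 35Q83, 35B25, 35A10, 76W05, 82D10.

\section{Introduction}

In a strong magnetic field each particle of a plasma gyrates rapidly around a slowly moving guiding center. Most reduced models of collisionless plasmas are obtained by averaging over this gyration. The particles also carry the currents that produce the field, so the field around which one averages is itself an unknown. Let $\eps$ be the ratio of the gyro-radius to the size of the system. The limit $\eps\to0$ can be posed at three levels:
\begin{enumerate}
\item all fields are given, and the Vlasov equation is linear;
\item the strong magnetic field is given, and the plasma produces an electric field or a small magnetic correction;
\item the strong magnetic field is produced and moved by the plasma.
\end{enumerate}
At the first level, Possanner \cite{Possanner} constructed averaging transformations of any finite order $N$ in the long-wavelength regime, and proved an $O(\eps^N)$ error bound for the averaged kinetic equation. This paper treats the third level. The expected limit is \emph{kinetic magnetohydrodynamics} (KMHD): the equations of ideal MHD with an anisotropic pressure, closed by drift-kinetic equations. To our knowledge no convergence theorem was available for this limit. The treatment of self-consistent magnetic fields, and its combination with quasineutrality, appear in Golse's list of open problems on gyrokinetic models \cite{Golse}. We prove the following:
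\begin{itemize}
\item KMHD has unique local analytic solutions, and its expansion in $\eps$ can be summed to exponential accuracy (Theorem \ref{thm1});
\item solutions of the Vlasov--Maxwell system converge strongly to KMHD, with an expansion to all orders, on a time interval independent of $\eps$ (Theorem \ref{thm2});
\item in the self-consistent fields, each particle conserves a corrected magnetic moment up to an exponentially small error (Corollary \ref{cor});
\item the restriction on the time interval imposed by kinetic instabilities is sharp (Theorem \ref{thm3}).
\end{itemize}

The main difficulty is that a magnetized plasma generally has instabilities at the scale of the gyro-radius. They grow like $e^{\gamma t/\eps}$ and KMHD does not see them. An approximation with error $O(\eps^N)$ is therefore useless, whatever the value of $N$. We obtain an exponentially small error in two steps. First, we describe velocity space as a family of rings, which removes all velocity derivatives except the one along the gyration. Second, we find the whole expansion, for particles and fields together, as the fixed point of one contraction in an algebra of formal series. A separate stability estimate shows that errors grow no faster than the local dispersion relation predicts.

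KMHD goes back to Chew, Goldberger and Low \cite{CGL} and to Grad \cite{Grad}; see also Kruskal and Oberman \cite{KO}. Its usual form is due to Kulsrud \cite{Kulsrud}. Burby and Sengupta \cite{BS} found its Hamiltonian structure by a formal slow-manifold reduction, and a relativistic version is derived in \cite{HS}. All these derivations are formal expansions.

Mathematical results on strong magnetic fields include \cite{FR} at the first level and \cite{Bostan,CI,FS,GSR} at the second. In these works the plasma does not move the dominant part of the field. Quasineutral limits of the Vlasov--Maxwell system towards electron MHD were proved by Brenier, Mauser and Puel \cite{BMP} and, for analytic data, by Gagnebin, Iacobelli, Rege and Rossi \cite{GIRR}. There the gyro-radius stays of order one and no averaging over the gyration takes place. Han-Kwan and Nguyen \cite{HKN} proved instability in the classical and quasineutral limits.

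We use several ideas from earlier work. The ring coordinates combine Grenier's multi-fluid representation \cite{Grenier96} with Burby's description of a guiding center as a loop \cite{Burby}. The norms on formal series are of the type used by Boutet de Monvel and Kr\'ee \cite{BK} and Wagschal \cite{Wagschal}. Optimal truncation is classical in averaging \cite{Neishtadt}. Exponentially small perturbations \cite{HKI} and weighted space-time estimates based on a frozen dispersion relation \cite{HKR} have been used for the quasineutral limit. The instability proof follows Grenier's scheme \cite{Grenier00}.

Section \ref{sec:prelim} introduces the equations and the ring coordinates. The results are stated in section \ref{sec:results}. Section \ref{sec:express} examines the growth rate in two cases, and section \ref{sec:proofs} contains the remaining proofs. Section \ref{sec:concl} lists what is left open.

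\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Positions lie in $\TT^3=(\RR/2\pi\mathbb Z)^3$ and $\nabla=\nabla_x$. The standard basis of $\RR^3$ is $(e_1,e_2,e_3)$, the rotation by $\varphi$ about $e_3$ is $R_\varphi$, and $\pa_\theta=(e_3\times w)\cdot\nabla_w$. A function of $w\in\RR^3$ is \emph{invariant} if it is unchanged by all $R_\varphi$.

There are finitely many species $s$, with charges $q_s\ne0$, masses $m_s>0$ and $\kappa_s=q_s/m_s$. We drop the index in formulas that concern one species. A state is $U=((f_s),E,B)$, and $\|U\|_{H^m}$ combines the $H^m(\TT^3\times\RR^3)$ norms of the $f_s$ with the $H^m(\TT^3)$ norms of the fields. The moments are
\begin{gather*}
(\varrho_\rmm,J_\rmm,S_\rmm)=\sum_sm_s\int(1,v,v\otimes v)f_s\,dv,\qquad
(\varrho_\rc,J_\rc,S_\rc)=\sum_sq_s\int(1,v,v\otimes v)f_s\,dv,\\
n_s=\int f_s\,dv,\qquad\varpi=\sum_sq_s\kappa_sn_s .
\end{gather*}
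Constants $C$ never depend on $\eps$.

\subsection{Equations of motion and scaling}

Choose units $\hat x,\hat B,\hat n,\hat m,\hat q$ for length, magnetic field, density, mass and charge. Measure velocities in units of the Alfv\'en speed $v_A=\hat B/\sqrt{\mu_0\hat n\hat m}$, time in units of $\hat x/v_A$, and $E$ in units of $v_A\hat B$. Two parameters remain,
$$
\eps=\frac{\hat m\,v_A}{\hat q\,\hat B\,\hat x},\qquad\delta=\frac{v_A}{c}.
$$
The Vlasov--Maxwell system for non-relativistic particles becomes
\begin{subequations}\label{VM}
\begin{gather}
\pa_tf_s+v\cdot\nabla f_s+\frac{\kappa_s}\eps(E+v\times B)\cdot\nabla_vf_s=0,\label{Vlasov}\\
\pa_tB+\nabla\times E=0,\qquad\eps(\nabla\times B-\delta^2\pa_tE)=J_\rc,\label{Maxwell}\\
\nabla\cdot B=0,\qquad\eps\delta^2\,\nabla\cdot E=\varrho_\rc.\label{Gauss}
\end{gather}
\end{subequations}
We let $\eps\to0$ with $\delta$ fixed. This is the classical expansion in the inverse charge \cite{CGL,Kulsrud}. Equivalently, one observes a fixed plasma on ever larger scales, since in the \emph{fast variables}
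$$
\vt=t/\eps,\qquad y=x/\eps
$$
the system is \eqref{VM} with $\eps=1$. In \cite{Possanner} the time-dependent fields are $O(\eps)$ relative to the guide field. Here they are of order one.

\subsection{The limit model}

The unknowns are a non-vanishing field $B$, a velocity $u_E\perp B$, a scalar $\cE$ (the limit of $E\cdot b/\eps$), and functions $F_s(t,x,v_\parallel,\mu)$. Put $\Lambda=|B|$, $b=B/\Lambda$ and $\bar V=u_E+v_\parallel b$. The moments are those of the gyrotropic distributions
\be\label{gyro}
f_s(t,x,v)=F_s(t,x,v_\parallel,\mu),\qquad v_\parallel=v\cdot b,\qquad\mu=\frac{|v-\bar V|^2}{2\Lambda}.
\ee

\begin{definition}({\bf Kinetic MHD}.)
The KMHD system is
\begin{subequations}\label{KMHD}
\begin{gather}
\pa_tF_s+\bar V\cdot\nabla F_s+a_{\parallel s}\,\pa_{v_\parallel}F_s=0,\qquad
a_{\parallel s}=\kappa_s\cE-b\cdot(\pa_t+\bar V\cdot\nabla)u_E-\mu\,b\cdot\nabla\Lambda,\label{DK}\\
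\pa_tB+\nabla\times E=0,\qquad\nabla\cdot B=0,\qquad E=-u_E\times B,\label{ind}\\
\pa_tJ_\rmm+\nabla\cdot S_\rmm=(\nabla\times B-\delta^2\pa_tE)\times B+\delta^2E\,\nabla\cdot E,\label{mom}\\
\varpi\,\cE=b\cdot(\nabla\cdot S_\rc),\qquad\varrho_\rc=0,\qquad J_\rc=0.\label{Ohm}
\end{gather}
\end{subequations}
\end{definition}

By \eqref{gyro}, $S_\rmm=J_\rmm\otimes J_\rmm/\varrho_\rmm+p_\parallel\,b\otimes b+p_\perp(I-b\otimes b)$, where $p_\parallel$ and $p_\perp$ are the total pressures. For $\delta=0$, \eqref{KMHD} is Kulsrud's system \cite{Kulsrud}. The terms with $\delta^2$ account for the displacement current and the electric force.

\subsection{Change of coordinates}

We replace $v$ by a label $w$ in a closed ball $\mathbb B\subset\RR^3$ centered at the origin, and leave $x$ unchanged. Let $\chi_s\ge0$ be smooth, invariant and supported in the interior of $\mathbb B$. We look for $f_s$ in the form
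\be\label{push}
\int\psi(v)f_s(t,x,v)\,dv=\int\psi\big(V_s(t,x,w)\big)\,h_s(t,x,w)\,\chi_s(w)\,dw\qquad\text{for all }\psi,
\ee
written $f=V_\#(\chi h)$. If $w\mapsto V$ is an embedding, this means $f\circ V=\chi h/|\det\nabla_wV|$. We ask that the label of each particle rotate about $e_3$ with frequency $-\kappa\Lambda/\eps$. With $D=\pa_t+V\cdot\nabla$ this gives the \emph{ring equations}
\begin{subequations}\label{ring}
\begin{align}
\eps DV-\kappa\Lambda\,\pa_\theta V-\kappa(E+V\times B)&=0,\label{ringV}\\
\eps\big(\pa_th+\nabla\cdot(hV)\big)-\kappa\Lambda\,\pa_\theta h&=0,\label{ringh}\\
\eps D\nu-\kappa\Lambda\,\pa_\theta\nu&=0.\label{ringnu}
\end{align}
\end{subequations}
The passive unknown $\nu$ will give the magnetic moment.

\begin{lemma}\label{lem:ring}
Let $\Lambda$ be any function of $(t,x)$, and let $r_V,r_h$ be the left-hand sides of \eqref{ringV}, \eqref{ringh}. Then $f=V_\#(\chi h)$ satisfies
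$$
\eps(\pa_t+v\cdot\nabla)f+\kappa(E+v\times B)\cdot\nabla_vf=V_\#(\chi r_h)-\nabla_v\cdot V_\#(\chi hr_V).
$$
\begin{proof}
For any function $\psi(v)$,
$$
\eps\pa_t(\psi(V)h)+\eps\nabla\cdot(V\psi(V)h)=\kappa\Lambda\,\pa_\theta(\psi(V)h)+h\big(\kappa(E+V\times B)+r_V\big)\cdot(\nabla_v\psi)(V)+r_h\psi(V).
$$
Integrate against $\chi\,dw$. The first term on the right drops out because $\chi$ is invariant.
\end{proof}
\end{lemma}

\section{Main results}\label{sec:results}

\subsection{Preliminaries}

\begin{assumption}\label{ass}
The initial data for KMHD satisfy the following conditions.
\begin{enumerate}
\item $B^\ini$ and $u^\ini$ are real-analytic on $\TT^3$, with $B^\ini\neq0$, $\nabla\cdot B^\ini=0$ and $u^\ini\cdot B^\ini=0$. There is an analytic frame $O^\ini:\TT^3\to SO(3)$ with $O^\ini e_3=b^\ini$.
\item $f_s^\ini(x,u^\ini+O^\ini w)=\chi_s(w)\,h_s^\ini(x,w)$, where $\chi_s\not\equiv0$ is as above and $h_s^\ini$ is positive, invariant and real-analytic on $\TT^3\times\mathbb B$.
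\item $\varrho_\rc^\ini=0$ and $J_\rc^\ini\cdot b^\ini=0$.
\end{enumerate}
\end{assumption}

The frame exists, for instance, whenever $b^\ini$ omits a point of the sphere. Truncated bi-Maxwellians with arbitrary positive analytic density and temperature profiles satisfy condition 2.

A datum for \eqref{VM} is \emph{admissible} if it is smooth, satisfies \eqref{Gauss}, and the $f_s$ are non-negative with compact support. For $\eps,\delta>0$ such a datum generates a unique smooth solution, which remains admissible. It can be continued as long as its $H^5$ norm and its velocity support stay bounded. This is the standard energy theory \cite{Kato,Wollman}: after cutting off $v$ in the coefficients outside the support, \eqref{VM} is a symmetric hyperbolic system with a bounded non-local term.

\subsection{Existence of the expansion}

\begin{prop}\label{prop}({\bf Formal solution}.)
Under Assumption \ref{ass} there are $T_0,C_1>0$ with the following property. For every $\delta\in[0,1]$, the equations \eqref{ring}, \eqref{Maxwell}, \eqref{Gauss}, with $\Lambda=|B|$ and moments computed by \eqref{push}, have a formal solution
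$$
\cU=\big((V_s,h_s,\nu_s),E,B,\Lambda\big)=\sum_{n\ge0}\eps^n\,\cU_n .
$$
The coefficients are real-analytic on $[0,T_0]\times\TT^3\times\mathbb B$, and for every derivative $\pa^\beta$ in $(t,x,w)$,
\be\label{Gevrey}
|\pa^\beta\cU_n|\le C_\beta\,C_1^n\,n!.
\ee
At $t=0$ the leading term has $B=B^\ini$, $E=-u^\ini\times B^\ini$, $V_s=u^\ini+O^\ini w$, $h_s=h_s^\ini$ and $\nu_s=(w_1^2+w_2^2)/(2|B^\ini|)$.
\begin{proof}See section \ref{proof:prop}.\end{proof}
\end{prop}

\begin{theorem}\label{thm1}({\bf Limit solution and exponential accuracy}.)
Under Assumption \ref{ass} there are $T_0,a_0>0$ such that the following holds for all $\delta\in[0,1]$.
\begin{enumerate}
\item KMHD has a unique solution on $[0,T_0]$ with the given data such that $B,u_E,\cE$ are real-analytic and the $f_s$ are smooth with compact support. We write $U_0=((f_{s,0}),E_0,B_0)$ for the corresponding state. It differs from the solution with $\delta=0$ by $O(\delta^2)$ in every $C^k$.
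\item For small $\eps$ there is a smooth state $U^\app$ on $[0,T_0]$ with $f_s^\app\ge0$ supported in a fixed velocity ball. It satisfies \eqref{Gauss} and Faraday's law exactly. It satisfies the other equations of \eqref{VM} up to residuals that are $O(e^{-a_0/\eps})$ in every $C^k$.
\item There are smooth $U_1,U_2,\dots$ such that, for every $N$ and in every $C^k$,
$$
U^\app=\sum_{n=0}^N\eps^nU_n+O(\eps^{N+1}),\qquad E^\app\cdot B^\app=\eps|B_0|\,\cE+O(\eps^2).
$$
\end{enumerate}
\begin{proof}See section \ref{proof:thm1}.\end{proof}
\end{theorem}

\subsection{An error estimate for kinetic MHD}

From now on $\delta\in(0,1]$ is fixed. If $(t,x)$ is frozen, then $U_0(t,x)$ is a homogeneous stationary solution of \eqref{VM}, because it is gyrotropic and has no charge or current.

\begin{definition}({\bf Kinetic growth rate}.)
Linearize \eqref{VM} in fast variables about the homogeneous state $U_0(t,x)$. Consider non-zero solutions proportional to $e^{\lambda\vt+ik\cdot y}$, smooth and compactly supported in $v$, with $\re\lambda>0$ and $k\in\RR^3$. Let $\gamma_*$ be the supremum of $\re\lambda$ over all such solutions and all $(t,x)\in[0,T_0]\times\TT^3$. If there are none, put $\gamma_*=0$.
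\end{definition}

Thus $\gamma_*$ is the largest growth rate given by the dispersion relation of a hot magnetized plasma. It is always finite, by the $L^2$ energy inequality for the linearized system.

\begin{theorem}\label{thm2}({\bf Convergence}.)
Suppose Assumption \ref{ass} holds. Let $\gamma>\gamma_*$, $m\ge5$ and $R>0$. There is an integer $M\ge m$ with the following property. Let
$$
0<a\le a_0,\qquad0<T\le T_0,\qquad\gamma T<a .
$$
For $\eps$ small enough, every admissible datum supported in $|v|\le R$ with
$$
\|U(0)-U^\app(0)\|_{H^M}\le e^{-a/\eps}
$$
generates a solution of \eqref{VM} on $[0,T]$, and
\be\label{error}
\|U(t)-U^\app(t)\|_{H^m}\le C\eps^{-m}e^{(\gamma t-a)/\eps}.
\ee
In particular, for every $N$,
$$
\sup_{[0,T]}\Big\|U-\sum_{n=0}^N\eps^nU_n\Big\|_{H^m}\le C_N\eps^{N+1},\qquad
\sup_{[0,T]}\Big\|\frac{E\cdot B}{\eps|B|}-\cE\Big\|_{H^m}\le C\eps .
$$
\begin{proof}See section \ref{proof:thm2}.\end{proof}
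\end{theorem}

The datum $U^\app(0)$ is itself admissible. Hence \emph{every} KMHD solution of Theorem \ref{thm1} is the strong limit of non-negative solutions of the Vlasov--Maxwell system on $[0,T]$, for any $T\le T_0$ with $\gamma_*T<a_0$. No stability hypothesis is needed for this. If $\gamma_*=0$, one may take $T=T_0$.

\begin{cor}\label{cor}({\bf Magnetic moment}.)
In the setting of Theorem \ref{thm2} there are smooth functions $\widehat\mu_s(t,x,v)=\mu+O(\eps)$, with $\mu$ as in \eqref{gyro}, defined near the support of $f_s^\app$. Along every characteristic of the exact solution that starts in the support of $f_s^\app(0)$, the function $\widehat\mu_s$ varies by at most $C\eps^{-m-1}e^{(\gamma T-a)/\eps}$ on $[0,T]$.
\begin{proof}See section \ref{proof:close}.\end{proof}
\end{cor}

\subsection{Sharpness}

Consider a homogeneous state $U^\eq$ with $B=e_3$, $E=0$ and $f_s=\chi_s(v)$, satisfying Assumption \ref{ass}. It solves both \eqref{VM} and KMHD for all times, and the construction gives $U^\app=U^\eq$.

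\begin{theorem}\label{thm3}({\bf Breakdown}.)
Suppose $0<\gamma<\gamma_*$ for such a state. There are $d\in\mathbb N$ and $\eta,L_0>0$ with the following property. For all $\eps=1/(dn)$, $n\in\mathbb N$, and all $L\ge L_0$, there are a time $t_\eps\le\eps L/\gamma$ and a solution of \eqref{VM} on $[0,t_\eps]$, with admissible datum supported in a fixed velocity ball, such that
$$
\|U(0)-U^\eq\|_{H^M}\le C_M\eps^{-M}e^{-L}\quad\text{for all }M,\qquad
\|(\delta E,B-e_3)(t_\eps)\|_{L^2}\ge\eta .
$$
Moreover, the total kinetic energy at time $t_\eps$ is smaller than that of $U^\eq$ by at least $\eta^2/4$.
\begin{proof}See section \ref{proof:thm3}.\end{proof}
\end{theorem}

\begin{remark}
The choice $L=a/\eps+(M+1)|\log\eps|$ shows that the threshold $a/\gamma_*$ in Theorem \ref{thm2} cannot be increased. The choice $L=\eps^{-1/2}$ gives data that are $O(\eps^\infty)$-close to $U^\eq$ in every Sobolev norm, for which the limit fails at times $t_\eps\to0$. By the last statement of Theorem \ref{thm3}, the failure persists after averaging in $x$.
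\end{remark}

\begin{remark}\label{rem:delta}
The numbers $T_0$ and $a_0$ do not depend on $\delta$, but $\gamma_*$ does. If $\gamma_*$ stays bounded as $\delta\to0$, a diagonal argument yields Kulsrud's system with $\delta=0$ on a fixed time interval, as the limit along some $\delta(\eps)\to0$. We do not prove such a bound, except in Lemma \ref{lem:stable}.
\end{remark}

\section{The growth rate $\gamma_*$ in two cases}\label{sec:express}

Both $\gamma_*=0$ and $\gamma_*>0$ occur. The first case below has a static leading order, so that $B=B^\ini+O(\eps)$ and $E=O(\eps)$. This is the first ordering of \cite{Possanner}, now with self-consistent fields.

\begin{lemma}\label{lem:stable}({\bf Isotropic equilibria}.)
In Assumption \ref{ass} let $u^\ini=0$, let $\chi_s$ be a non-increasing function of $|w|$, and let $h_s^\ini=h_s^\ini(x)$. Suppose that $B^\ini\cdot\nabla h_s^\ini=0$ and $(\nabla\times B^\ini)\times B^\ini=\nabla p$, where $p$ is the total pressure. Then $U_0$ is stationary and $\gamma_*=0$ for every $\delta$.
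\begin{proof}
The data solve \eqref{KMHD} with $\cE=0$. For stability we use Newcomb's energy argument (see \cite{Bernstein}). Write $\nabla_vf_{s,0}=-\omega_sv$ with $\omega_s\ge0$ radial. A growing mode $(\phi_s,E',B')$ has $\phi_s=\omega_sg_s$, where
$$
(\lambda+ik\cdot v+\kappa_sv\times B_0\cdot\nabla_v)g_s=\kappa_sE'\cdot v .
$$
Multiply by $m_s\omega_s\bar g_s$, integrate, and add the energy identity for Maxwell's equations. This gives $\re\lambda\,(\sum_sm_s\int\omega_s|g_s|^2dv+\delta^2|E'|^2+|B'|^2)=0$, so the mode vanishes.
\end{proof}
\end{lemma}

The second case is the whistler instability \cite{KP}. We include a proof for compactly supported distributions.

\begin{lemma}\label{lem:whistler}({\bf Weak anisotropy}.)
Consider $U^\eq$ with electrons $(q,m)=(-1,1)$ and ions $(q,m)=(1,m_i)$, both of unit density. For every $A>0$ there are $r_A,R_A>0$ such that $\gamma_*>0$ whenever the ions are isotropic and supported in $|v|\le r_A$, and
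$$
f_e=\Phi\Big(v_3^2+\frac{v_1^2+v_2^2}{1+A}\Big),\qquad\Phi\ge0\text{ smooth with compact support},\quad\Phi>0\text{ on }[0,R_A^2].
$$
\begin{proof}
Take $E'=(e_1+ie_2)e^{i(ky_3-\omega\vt)}$ and $B'=(k/\omega)\,e_3\times E'$, with $k>0$ and $\im\omega>0$. For a species with profile $\Phi$ and anisotropy $A$, the linearized Vlasov equation is solved by
$$
\phi=-i\kappa\,(v\cdot E')\,\frac{2\Phi'}{1+A}\,\frac{1+Akv_3/\omega}{\omega-kv_3+\kappa}.
$$
For the ions put $A=0$ here. Let $g_s(v_3)$ be the marginal of $f_s$, and $I_s=\int g_s\,(\omega-kv_3+\kappa_s)^{-1}dv_3$. After an integration by parts in $(v_1,v_2)$, Amp\`ere's law becomes
$$
\mathcal D(\omega,k):=k^2-\delta^2\omega^2-A+\big((1+A)\omega-A\big)I_e+\frac\omega{m_i}I_i=0 .
$$
Put $\omega_0=A/(1+A)$. For cold ions, $\mathcal D(\omega_0,k)=k^2-k_c^2$ with
$$
k_c^2=\delta^2\omega_0^2+A-\frac{\omega_0}{1+m_i\omega_0}>0 .
$$
If $r_A$ is small, $I_i$ is real on the real axis and $C^1$-close to its cold value near $(\omega_0,k_c)$. So $\mathcal D(\omega_0,\cdot)$ has a zero $k_0>k_c/2$ with $\pa_k\mathcal D>0$. Take $R_A=2/k_c$. Then $g_e>0$ at the resonant velocity $v_0=(\omega_0-1)/k_0$.

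By Plemelj's formula $I_e$ is smooth up to the real axis, and
$$
\im\pa_\omega\mathcal D(\omega_0,k_0)=-\pi(1+A)\,g_e(v_0)/k_0\ne0 .
$$
Apply the implicit function theorem to a $C^1$ extension of $\mathcal D$. It gives a root $\omega(k)$ with $\im\omega'(k_0)\ne0$. Hence $\im\omega(k)>0$ on one side of $k_0$.
\end{proof}
\end{lemma}

For $\Phi$ one may take a truncated Gaussian. The pressure and the anisotropy can then be arbitrarily small, far below the firehose and mirror thresholds of KMHD.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition \ref{prop}}\label{proof:prop}

We first define an algebra of formal series. We then write the equations as a contraction in this algebra, and finally check that its fixed point solves the original problem. All constants in this section are uniform in $\delta\in[0,1]$.

\subsubsection{An algebra of formal series}

Let $\cB$ be the Banach algebra of bounded holomorphic functions, real on real points, on a small neighborhood $\{w\in\mathbb C^3:\operatorname{dist}(w,\mathbb B)<\rho\}$. Rotations act on scalars by $T_\varphi h=h\circ R_\varphi$ and on vectors by $T_\varphi Y=R_{-\varphi}\,Y\circ R_\varphi$. The generators are $\cR h=\pa_\theta h$ and $\cR Y=\pa_\theta Y-e_3\times Y$. In both cases put
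$$
\Pi=\frac1{2\pi}\int_0^{2\pi}T_\varphi\,d\varphi,\qquad K=\frac1{2\pi}\int_0^{2\pi}(\varphi-\pi)\,T_\varphi\,d\varphi .
$$
These operators are bounded on $\cB$ and $\cB^3$, and
\be\label{K}
\cR\Pi=0,\qquad\Pi K=0,\qquad\cR K=I-\Pi .
\ee

Fix $r>0$ and $\tau\in(0,1]$. For $p=0,1,2,\dots$ let $\cX^p$ be the Banach space of formal series $Z=\sum_{n,j}\eps^n\frac{t^j}{j!}Z_{nj}(x)$, with $Z_{nj}\in C^\infty(\TT^3;\cB)$, for which
$$
\|Z\|_{(p)}=\sum_{n,j,\alpha}\frac{\tau^{3n+j}\,r^{|\alpha|}}{(n+j+|\alpha|+p)!}\,\sup_x\|\pa_x^\alpha Z_{nj}(x)\|_\cB<\infty .
$$

\begin{lemma}\label{lem:alg}
One has $\|Z\|_{(p+1)}\le\|Z\|_{(p)}$, $\|Z|_{t=0}\|_{(p)}\le\|Z\|_{(p)}$, and
\begin{gather*}
\|ZZ'\|_{(p+p')}\le\|Z\|_{(p)}\|Z'\|_{(p')},\qquad
\|\pa_{x_i}Z\|_{(p+1)}\le r^{-1}\|Z\|_{(p)},\qquad
\|\pa_tZ\|_{(p+1)}\le\tau^{-1}\|Z\|_{(p)},\\
\|\eps Z\|_{(p)}=\tau^3\|Z\|_{(p+1)},\qquad\Big\|\int_0^tZ\Big\|_{(p)}=\tau\|Z\|_{(p+1)} .
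\end{gather*}
\begin{proof}
All statements but the product rule follow by shifting indices. For the product, let $N_i=n_i+j_i+|\alpha_i|$, $i=1,2$, be the orders of two factors in Leibniz's formula. By Vandermonde's identity,
$$
\binom{j_1+j_2}{j_1}\binom{\alpha_1+\alpha_2}{\alpha_1}\le\frac{(N_1+N_2+p+p')!}{(N_1+p)!\,(N_2+p')!}.\qedhere
$$
\end{proof}
\end{lemma}

A real-analytic function of $(x,w)$ belongs to $\cX^0$ if $\rho$ and $r$ are small, and its norm does not depend on $\tau$. We fix $\rho$ and $r$ so that this applies to the data and to the initial values of $\Lambda^{\pm1}$, $\varpi^{-1}$, $n_1^{-1}$ and $(\varrho_\rmm+\delta^2\Lambda^2)^{-1}$.

\subsubsection{The contraction}

The slow and the fast unknowns are
$$
\bar Z=\big(B,u,(\bar Y_s,\bar h_s,\bar\nu_s)\big),\qquad\wt Z=\big(E_\parallel,(\wt Y_s,\wt h_s,\wt\nu_s)\big).
$$
Here $B,u,E_\parallel$ are independent of $w$. The other slow unknowns lie in the range of $\Pi$, and the other fast unknowns lie in its kernel. Put
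$$
\bar Z^\ini=\Big(B^\ini,u^\ini,\Big(w,h_s^\ini,\frac{w_1^2+w_2^2}{2|B^\ini|}\Big)\Big).
$$
We work on the closed ball
\be\label{ball}
\|\bar Z-\bar Z^\ini\|_{(0)}+\tau^{-1}\|\wt Z\|_{(0)}\le\eta_0,
\ee
with the metric given by this weighted norm. Define $Y=\bar Y+\wt Y$, $h=\bar h+\wt h$, $\nu=\bar\nu+\wt\nu$, $\Lambda=(B\cdot B)^{1/2}$, $b=B/\Lambda$, and
\begin{gather*}
O=\Big(I+\Omega+\frac{\Omega^2}{1+b\cdot b^\ini}\Big)O^\ini,\qquad\Omega=b\,(b^\ini)^\top-b^\ini\,b^\top,\\
V=u+OY,\qquad E=-u\times B+E_\parallel b .
\end{gather*}
By Rodrigues' formula, $O$ is a rotation with $Oe_3=b$. Inverses and square roots are defined by their power series about the initial values. We fix $\eta_0$, independently of $\tau$, so that these series converge on \eqref{ball} and define bounded Lipschitz maps into $\cX^0$.

Let $\dot B=-\nabla\times E$, and let $\dot O$ be the derivative of $O$ with respect to $B$ in the direction $\dot B$. Put
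$$
\cI=\nabla\times B-\delta^2\pa_tE,\qquad\widehat\cE=\varpi^{-1}\,b\cdot(\nabla\cdot S_\rc+\eps\,\pa_t\cI),\qquad Y_\rmm=\sum_sm_s\int h_sY_s\chi_s\,dw,
$$
and let $Y_\rmm^\perp=Y_\rmm-(Y_\rmm\cdot e_3)e_3$. The \emph{fast equations} are
\be\label{fast}
E_\parallel=\eps\widehat\cE,\qquad
(\wt Y,\wt h,\wt\nu)=\frac\eps{\kappa\Lambda}\,K\Big(O^\top DV,\ \pa_th+\nabla\cdot(hV),\ D\nu\Big).
\ee
The \emph{slow equations} are
\be\label{slow}
\begin{gathered}
\pa_tB=\dot B,\qquad\pa_t\bar h=-\Pi\,\nabla\cdot(hV),\qquad\pa_t\bar\nu=-\Pi(V\cdot\nabla\nu),\\
\pa_t\bar Y=\kappa\widehat\cE e_3-\Pi\big(O^\top(\dot OY+V\cdot\nabla V)\big),\qquad
\pa_tu=\frac{(I-b\otimes b)\,\cG}{\varrho_\rmm+\delta^2\Lambda^2},
\end{gathered}
\ee
where
\begin{align*}
\cG={}&-\nabla\cdot S_\rmm+(\nabla\times B)\times B+\delta^2E\,\nabla\cdot E+u\,\nabla\cdot J_\rmm\\
&-\dot OY_\rmm-O\,\pa_tY_\rmm^\perp+\delta^2\big(u\times\dot B-\pa_t(E_\parallel b)\big)\times B .
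\end{align*}
The initial value of $\bar Z$ is $\bar Z^\ini$, with two corrections for the species $s=1$:
$$
\bar h_1|_{t=0}=(1+\sigma_1)h_1^\ini,\qquad\bar Y_1|_{t=0}=w+\sigma_2e_3,
$$
\be\label{sigma}
\sigma_1=\frac{\eps\delta^2\nabla\cdot E}{q_1n_1^\ini}\bigg|_{t=0},\qquad
\sigma_2=\frac{\eps\,b\cdot\cI-\sum_sq_s\int\wt h_s\wt Y_{s,3}\,\chi_s\,dw-q_1\sigma_1\int h_1^\ini w_3\,\chi_1\,dw}{q_1(1+\sigma_1)\,n_1^\ini}\bigg|_{t=0}.
\ee
They will enforce Gauss's law and the parallel Amp\`ere law at $t=0$. Integrating \eqref{slow} in $t$ turns \eqref{fast}--\eqref{sigma} into a fixed-point problem for $(\bar Z,\wt Z)$.

Call an expression $\cO_p(\tau^l)$ if it maps the ball \eqref{ball} into $\cX^p$ with bound and Lipschitz constant at most $C\tau^l$, where $C$ is independent of $\tau$. By Lemma \ref{lem:alg}, the pairs $(p,l)$ add under products and change as follows:
$$
\nabla:(+1,0),\qquad\pa_t:(+1,-1),\qquad\eps:(-1,+3),\qquad\textstyle\int_0^t:(-1,+1).
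$$
The slow unknowns, $V$, $E$, $O$ and the moments are $\cO_0(1)$, while $\wt Z=\cO_0(\tau)$. Hence $\cI=\cO_1(\tau^{-1})$, $\eps\pa_t\cI=\cO_1(\tau)$ and $\widehat\cE=\cO_1(1)$. The right-hand sides of \eqref{fast}, as well as $\sigma_1$ and $\sigma_2$, are therefore $\cO_0(\tau^2)$.

The vector $\int\bar h\bar Y\chi\,dw$ is fixed by all $R_\varphi$, so it is parallel to $e_3$. Thus every term of $Y_\rmm^\perp$ contains a fast unknown, and $Y_\rmm^\perp=\cO_0(\tau)$. It follows that the two time derivatives in $\cG$ are $\cO_1(1)$. All right-hand sides of \eqref{slow} are then $\cO_1(1)$, and their time integrals are $\cO_0(\tau)$.

In the weighted norm of \eqref{ball}, the map thus has Lipschitz constant at most $C\tau$ and takes values within $C\tau$ of the center. We fix $\tau$ so small that it is a contraction of the ball. The map depends Lipschitz-continuously on $\delta^2$, and so does its fixed point. At the fixed point, $\wt Z$, $\sigma_1$ and $\sigma_2$ vanish at order $\eps^0$.

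\subsubsection{The fixed point solves the equations}

Faraday's law is the first equation of \eqref{slow}. It gives $\nabla\cdot B=0$ and $\pa_tO=\dot O$. The slow equation for $\bar h$ says that $\Pi(\pa_th+\nabla\cdot(hV))=0$. With \eqref{fast} and \eqref{K} this gives \eqref{ringh}. Equation \eqref{ringnu} follows in the same way.

Next, $b\cdot\pa_tu=0$ by construction, so $\Pi(O^\top\pa_tu)=0$. The slow equation for $\bar Y$ therefore says
\be\label{PiDV}
\Pi(O^\top DV)=\kappa\widehat\cE e_3 .
\ee
By \eqref{fast} and \eqref{K}, $\kappa\Lambda\cR Y=\eps O^\top DV-\kappa E_\parallel e_3$. Multiply by $O$ and use $E+V\times B=E_\parallel b-\Lambda\,O(e_3\times Y)$. The result is \eqref{ringV}.

The computation in Lemma \ref{lem:ring} is valid for formal series when $\psi$ is a polynomial. With $\psi=1$ and $\psi=v$ it gives the continuity equations for mass and charge, and
\be\label{moments}
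\eps(\pa_tJ_\rmm+\nabla\cdot S_\rmm)=\varrho_\rc E+J_\rc\times B,\qquad
\eps\,b\cdot(\pa_tJ_\rc+\nabla\cdot S_\rc)=\varpi E_\parallel .
\ee
It remains to show that the defects in the laws of Gauss and Amp\`ere,
$$
G=\varrho_\rc-\eps\delta^2\nabla\cdot E,\qquad\cA=J_\rc-\eps\cI,
$$
vanish. Conservation of charge gives $\pa_tG+\nabla\cdot\cA=0$.

We have $J_\rmm=\varrho_\rmm u+OY_\rmm$, $\pa_t\varrho_\rmm=-\nabla\cdot J_\rmm$ and $(\pa_tu\times B)\times B=-\Lambda^2\pa_tu$. With these identities, the equation for $u$ in \eqref{slow} becomes
$$
(I-b\otimes b)\big(\pa_tJ_\rmm+\nabla\cdot S_\rmm-\cI\times B-\delta^2E\,\nabla\cdot E\big)=0 .
$$
By the first identity in \eqref{moments}, the perpendicular part of $GE+\cA\times B$ vanishes. That is, $(\cA-Gu)\times B=0$, so $\cA=Gu+G'b$ for a scalar $G'$. The second identity in \eqref{moments}, with $E_\parallel=\eps\widehat\cE$, gives $b\cdot\pa_t\cA=0$. Hence
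$$
\pa_tG=-\nabla\cdot(Gu+G'b),\qquad\pa_tG'=-(b\cdot u)\,\pa_tG .
$$

At $t=0$ we have $b\cdot u=0$, and condition 3 of Assumption \ref{ass} gives $\varrho_\rc=q_1\sigma_1n_1^\ini$ and
$$
b\cdot J_\rc=q_1\sigma_1\int h_1^\ini w_3\chi_1\,dw+q_1(1+\sigma_1)n_1^\ini\sigma_2+\sum_sq_s\int\wt h_s\wt Y_{s,3}\chi_s\,dw .
$$
So \eqref{sigma} means that $G=G'=0$ at $t=0$. Induction on the power of $t$ shows that $G=G'=0$. This proves \eqref{Maxwell} and \eqref{Gauss}.

Finally we sum in $t$. Let $Z\in\cX^p$, let $Z_n$ be its coefficient of $\eps^n$, and put $N=n+j+|\alpha|+p$. For $|t|\le\tau/2$,
$$
\|\pa_t^j\pa_x^\alpha Z_n(t)\|_\cB\le\frac{\|Z\|_{(p)}}{\tau^{3n+j}r^{|\alpha|}}\sum_{l\ge0}\frac{(N+l)!}{l!\,2^l}
=\frac{\|Z\|_{(p)}}{\tau^{3n+j}r^{|\alpha|}}\,2^{N+1}N! .
$$
This proves analyticity. Since $N!\le2^Nn!\,(N-n)!$, it also proves \eqref{Gevrey} with $C_1=4\tau^{-3}$; derivatives in $w$ are controlled by Cauchy's estimates. We choose $T_0\le\tau/2$ so that, at order $\eps^0$ and on $[0,T_0]\times\TT^3\times\mathbb B$,
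\be\label{embed}
h_s\ge\tfrac12\min h_s^\ini,\qquad|\nabla_wY_s-I|\le\tfrac14 .
\ee
\qed

\subsection{Proof of Theorem \ref{thm1}}\label{proof:thm1}

\subsubsection{The leading order}

In this subsection all quantities are taken at order $\eps^0$, and $\cE$ is the leading term of $\widehat\cE$. Then $Y=\bar Y$ and $h=\bar h$. By \eqref{embed}, $w\mapsto V$ is an embedding of the convex set $\mathbb B$. So $f=V_\#(\chi h)$ is smooth and compactly supported. It is gyrotropic because $Y\circ R_\varphi=R_\varphi Y$.

Let $u_E=(I-b\otimes b)u$. Equation \eqref{ind} is clear, and \eqref{Ohm} follows from the definition of $\widehat\cE$ and from $G=\cA=0$. Inserting $\varrho_\rc=\eps\delta^2\nabla\cdot E$ and $J_\rc=\eps\cI$ in \eqref{moments} gives \eqref{mom}.

To obtain \eqref{DK}, write $V=\bar V+v_\perp$ with $\bar V=u_E+v_\parallel b$ and $v_\perp\perp b$. The functions $v_\parallel$ and $|v_\perp|^2=2\mu\Lambda$ of $(t,x,w)$ are invariant. If $\langle\cdot\rangle$ denotes the average over rotations of $w$, then
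$$
\langle v_\perp\rangle=0,\qquad\langle v_\perp\otimes v_\perp\rangle=\mu\Lambda\,(I-b\otimes b).
$$
Put $\bar D=\pa_t+\bar V\cdot\nabla$. Pairing \eqref{PiDV} with $e_3$ and with $O^\top v_\perp$, both of which lie in the range of $\Pi$, gives
\begin{align*}
\kappa\cE&=\langle b\cdot DV\rangle=\bar Dv_\parallel+b\cdot\bar Du_E-\mu\Lambda\,\nabla\cdot b,\\
0&=\langle v_\perp\cdot DV\rangle=\bar D(\mu\Lambda)+\mu\Lambda\,(I-b\otimes b):\nabla\bar V .
\end{align*}
Now $\Lambda\nabla\cdot b=-b\cdot\nabla\Lambda$. Also \eqref{ind}, with $E=-\bar V\times B$, gives $\bar D\Lambda=-\Lambda\,(I-b\otimes b):\nabla\bar V$. Together with \eqref{slow} we obtain
$$
\bar Dv_\parallel=a_\parallel,\qquad\bar D\mu=0,\qquad\pa_th+\nabla\cdot(h\bar V)=0,\qquad\bar D\nu=0 .
$$
In particular $\nu=\mu$, since they agree at $t=0$.

The image of $\chi h\,dw$ under $w\mapsto(v_\parallel,\mu)$ has density $2\pi\Lambda F$. Regarding $(v_\parallel,\mu)$ as independent variables, we therefore have
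$$
\pa_t(\Lambda F)+\nabla\cdot(\Lambda F\bar V)+\pa_{v_\parallel}(\Lambda Fa_\parallel)=0 .
$$
The same equation holds with $F=1$, because $\pa_t\Lambda+\nabla\cdot(\Lambda\bar V)=\Lambda\,b\cdot(b\cdot\nabla)u_E=-\Lambda\,\pa_{v_\parallel}a_\parallel$. This proves \eqref{DK}.

For uniqueness, note that $B,u_E,F_s$ determine $\cE$ by \eqref{Ohm} and $\pa_tB$ by \eqref{ind}. They then determine $b\cdot\pa_tu_E=-u_E\cdot\pa_tb$, and $\pa_tF_s$ by \eqref{DK}. The perpendicular part of \eqref{mom} determines that of $\pa_tu_E$, whose coefficient is $\varrho_\rmm+\delta^2\Lambda^2>0$. By induction, the data determine all time derivatives at $t=0$. So the analytic fields are unique, and then $F_s$ is unique by the linear equation \eqref{DK}. The $O(\delta^2)$ bound follows from the Lipschitz dependence of the fixed point on $\delta^2$.

\subsubsection{Truncation}

Let $N_\eps=\lfloor1/(2C_1\eps)\rfloor$. Keep the terms $n\le N_\eps$ in the series for $h_s$, and the terms $n\le N_\eps-1$ in the other components of $\cU$. Denote the sums by a superscript ``app''. By \eqref{Gevrey} and $n!\le N_\eps^n$,
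$$
|\eps^n\pa^\beta\cU_n|\le C_\beta2^{-n}\quad(n\le N_\eps),\qquad
\sum_{N<n\le N_\eps}|\eps^n\pa^\beta\cU_n|\le C_{\beta,N}\,\eps^{N+1}.
$$
Faraday's law and \eqref{Gauss} are linear, and with this choice of orders they hold exactly.

The ring equations and Amp\`ere's law are at most quadratic in $\cU$, with coefficients of degree at most one in $\eps$. In their residuals all powers of $\eps$ below $N_\eps$ cancel. The remaining terms, and their derivatives, are bounded by
$$
C\sum_{n_1+n_2\ge N_\eps-1}2^{-n_1-n_2}\le CN_\eps2^{-N_\eps}\le C\eps\,e^{-a_0/\eps},\qquad a_0=\frac{\log2}{4C_1}.
$$

By \eqref{embed}, for small $\eps$ we have $h^\app>0$, and $w\mapsto V^\app$ is an embedding whose inverse has bounded derivatives. Put $f^\app=V^\app_\#(\chi h^\app)$. Lemma \ref{lem:ring} gives statement 2.

Replacing $V^\app,h^\app$ by their expansions to order $N$ changes $f^\app$ by $O(\eps^{N+1})$ in every $C^k$. The resulting function is smooth in $(\eps,t,x,v)$, and Taylor's formula gives the expansion in statement 3. The formula for $E^\app\cdot B^\app$ follows from the formal identity $E\cdot B=\eps\Lambda\widehat\cE$. \qed

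\subsection{Proof of Theorem \ref{thm2}}\label{proof:thm2}

We begin with the velocity supports. Suppose $(E,B)$ is within $C\eps$ of $(E_0,B_0)$ in $L^\infty$, so that $|E+u_E\times B|\le C\eps$. Along a characteristic,
$$
\frac d{dt}(v-u_E)=\frac\kappa\eps(v-u_E)\times B+\frac\kappa\eps(E+u_E\times B)-(\pa_t+v\cdot\nabla)u_E .
$$
The first term is orthogonal to $v-u_E$. By Gronwall's lemma,
\be\label{supp}
1+|v(t)|\le C(1+|v(t')|)\qquad\text{for }t,t'\in[0,T_0].
\ee

From now on we use the fast variables $(\vt,y)$. The torus has side $2\pi/\eps$, and the Sobolev and Moser inequalities hold with uniform constants. For a reference state $U^a$, write
$$
W=U-U^a=((\phi_s),E',B'),\qquad X=(\delta E',B'),\qquad\ell_s(X)=\kappa_s(E'+v\times B').
$$
Then
\be\label{diff}
\begin{aligned}
\big(\pa_\vt+v\cdot\nabla_y+\kappa_s(E^a+v\times B^a)\cdot\nabla_v\big)\phi_s+\ell_s(X)\cdot\nabla_vf_s^a&=g_s,\\
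(\pa_\vt+\cM)X+\delta^{-1}(J_\rc[\phi],0)&=g_X .
\end{aligned}
\ee
Here $\cM$ is the skew-adjoint Maxwell operator. The source $g=((g_s),g_X)$ is the sum of the nonlinear terms $-\ell_s(X)\cdot\nabla_v\phi_s$ and of minus the residual of $U^a$.

\subsubsection{High derivatives}

\begin{lemma}\label{lem:energy}
Suppose $f_s$ and $f_s^a$ are supported in $|v|\le R_1$, and $|\nabla_vf_s^a|\le K_0$. There is $\Gamma=\Gamma(R_1,K_0,\delta)\ge1$, independent of $M$, with the following property. Let $M\ge5$, and let the $(y,v)$-derivatives of $U^a$ of order at most $M+1$ be bounded by $K_M$. There are a norm $|\cdot|_M$ equivalent to that of $H^M$ and a number $\zeta>0$ such that
$$
\frac d{d\vt}|W|_M\le\Gamma\,|W|_M+C\|\text{\rm residual}\|_{H^M},
$$
provided that $\|W\|_{W^{1,\infty}}\le\zeta$ and that those derivatives of $U^a$ which contain $\nabla_y$ are bounded by $\zeta$.
\begin{proof}
For $\beta\in(0,1]$, and with Euclidean norms on tensors, put
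$$
|W|_M^2=\sum_s\sum_{l+j\le M}\beta^{2j}\|\nabla_y^l\nabla_v^j\phi_s\|_{L^2}^2+\sum_{l\le M}\|\nabla_y^lX\|_{L^2}^2 .
$$
Differentiate \eqref{diff} and take the scalar product. The transport and Maxwell operators are skew. The other terms are as follows, where $C_M$ depends on $M,K_M,R_1,\delta$.
\begin{itemize}
\item The commutator of $\nabla_v$ with $v\times B^a\cdot\nabla_v$ acts antisymmetrically on the tensor indices and contributes zero.
\item The commutator of $\nabla_v$ with $v\cdot\nabla_y$ replaces $\nabla_v$ by $\nabla_y$. It contributes at most $C_M\beta|W|_M^2$. So do the terms $\nabla_y^l\nabla_v^j(\ell_s(X)\cdot\nabla_vf_s^a)$ with $j\ge1$.
\item The terms $\ell_s(\nabla_y^lX)\cdot\nabla_vf_s^a$ and $J_\rc[\nabla_y^l\phi]$ contribute at most $(\Gamma-1)|W|_M^2$, with $\Gamma$ depending only on $R_1,K_0,\delta$.
\item Terms in which $\nabla_y$ falls on $U^a$ contribute at most $C_{M,\beta}\,\zeta|W|_M^2$. The same bound holds for the nonlinear terms, by Moser's commutator inequality and $\nabla_v\cdot\ell_s(X)=0$.
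\end{itemize}
Choose first $\beta$ and then $\zeta$ small.
\end{proof}
\end{lemma}

\subsubsection{The linear estimate}

Let $U^a=U^\app$ and $0<\vt_1\le T_0/\eps$. Write $\|W\|_\gamma^2=\int_0^{\vt_1}e^{-2\gamma\vt}\|W(\vt)\|_{L^2}^2\,d\vt$.

\begin{lemma}\label{lem:linear}
Let $\gamma>\gamma_*$. Consider \eqref{diff} as a linear system with given $g$, the data and the source being supported in $|v|\le R_1$. For small $\eps$, uniformly in $\vt_1$,
$$
\sup_{[0,\vt_1]}e^{-\gamma\vt}\|W(\vt)\|_{L^2}+\|W\|_\gamma\le C\big(\|W(0)\|_{L^2}+\|g\|_\gamma\big).
$$
\begin{proof}
\emph{Step 1: reduction to the fields.} Extend $X$ by zero to $\vt<0$. Integration along the characteristics of $(E^a,B^a)$ gives $\delta^{-1}(J_\rc[\phi],0)=\cC X+J^0$, where $J^0$ comes from $\phi_s(0)$ and $g_s$, and
\be\label{cond}
\cC=\sum_s\int_0^\infty\cC_{s,\xi}\,d\xi,\qquad
(\cC_{s,\xi}X)(\vt,y)=\int\alpha_s(\xi,\vt,y,v)\,X\big(\vt-\xi,\,y-\Delta_s(\xi,\vt,y,v)\big)\,dv .
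\ee
Here $y-\Delta_s$ is the position at time $\vt-\xi$ of the characteristic through $(y,v)$ at time $\vt$. The matrix $\alpha_s$ is the coefficient of $X$ in $-\delta^{-1}q_s(v,0)\,\ell_s(X)\cdot\nabla_vf_s^a$, with the factor $\ell_s(X)\cdot\nabla_vf_s^a$ evaluated at the earlier point of that characteristic.

By \eqref{supp}, $\alpha_s$ is bounded, it is supported in a fixed velocity ball, and $|\Delta_s|\le C\xi$ on its support. The Cauchy--Schwarz inequality in $v$ and the conservation of phase-space volume give
\be\label{Cbound}
\|\cC_{s,\xi}X\|_\gamma\le Ce^{-\gamma\xi}\|X\|_\gamma .
\ee
The uncoupled transport and Maxwell flows are isometries of $L^2$, and $\gamma>0$. So $\|J^0\|_\gamma$, and the norm $\|\cdot\|_\gamma$ of the free Maxwell wave with datum $X(0)$, are bounded by the right-hand side of the lemma. After subtracting this wave, it suffices to prove
\be\label{goal}
\|X\|_\gamma\le C\|PX\|_\gamma,\qquad P=\pa_\vt+\cM+\cC,\qquad\text{when }X(0)=0 .
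\ee
The bound for $\phi_s$ and the supremum bound then follow from Duhamel's formula.

\emph{Step 2: frozen coefficients.} Let $P^0$ and $\cC^0$ be the same operators for the homogeneous state $U_0(t,x)$. Then $\alpha_s$ and $\Delta_s$ depend only on $(\xi,v)$. The map $v\mapsto\Delta_s$ is affine, with determinant
\be\label{det}
\xi\Big(\frac{2\sin(\kappa_s|B_0|\xi/2)}{\kappa_s|B_0|}\Big)^2,
\ee
which is non-zero for almost every $\xi$. The Laplace--Fourier symbol of $P^0$ is
\be\label{symbol}
\lambda+\cM(k)+\widehat\cC(\lambda,k),\qquad\widehat\cC=\sum_s\int_0^\infty e^{-\lambda\xi}\int\alpha_s\,e^{-ik\cdot\Delta_s}\,dv\,d\xi .
\ee
For $\re\lambda>0$, its null vectors correspond exactly to the growing plane waves in the definition of $\gamma_*$. The constraints \eqref{Gauss} hold automatically for such waves, since $\lambda\neq0$. So the symbol is invertible for $\re\lambda\ge\gamma$.

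In this half-plane $|(\lambda+\cM(k))^{-1}|\le1/\gamma$, and this inverse tends to zero as $|\lambda|\to\infty$ with $k$ bounded. Moreover $\widehat\cC$ is bounded. It tends to zero as $|k|\to\infty$, by \eqref{det}, the Riemann--Lebesgue lemma and dominated convergence. These limits are uniform in $(t,x)$ by compactness. Hence the inverse of \eqref{symbol} is holomorphic in $\lambda$ and uniformly bounded for $\re\lambda\ge\gamma$. By the Plancherel and Paley--Wiener theorems, $P^0$ has a bounded causal inverse. So \eqref{goal} holds for $P^0$, uniformly in $(t,x)$ and $\vt_1$.

\emph{Step 3: localization.} Take a partition of unity $\sum_l\psi_l^2=1$ in $z=(\vt,y)$, with supports of diameter at most $CH$, such that
$$
\sum_l|\psi_l(z)-\psi_l(z')|^2\le C|z-z'|^2/H^2 .
$$
Since $|\Delta_s|\le C\xi$, the proof of \eqref{Cbound} shows that
$$
\Big(\sum_l\|[P,\psi_l]X\|_\gamma^2\Big)^{1/2}\le\frac CH\Big(1+\int_0^\infty\xi e^{-\gamma\xi}d\xi\Big)\|X\|_\gamma .
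$$
Let $\cC^0_l$ be frozen at a point of the support of $\psi_l$ with $0\le\vt\le\vt_1$. We claim that for fixed $H$, uniformly in $l$ and $\vt_1$,
\be\label{claim}
\|(\cC-\cC_l^0)\psi_lX\|_\gamma\le o(1)\,\|\psi_lX\|_\gamma\qquad(\eps\to0).
\ee
By compactness we may consider a sequence along which the freezing points converge to some $(t,x)$. By \eqref{Cbound} and dominated convergence, it suffices to treat one species and one value of $\xi$ for which \eqref{det} is non-zero at $(t,x)$.

Only points within distance $C(H+\xi)$ of the freezing point are involved. There $U^a$ converges to $U_0(t,x)$ with all derivatives. So $\alpha_s$ and $\Delta_s$ converge to their frozen values in $C^1$ with respect to $v$. In particular $v\mapsto\Delta_s$ is a diffeomorphism on a ball containing the support of $\alpha_s$. Changing variables from $v$ to $\Delta_s$ in \eqref{cond}, we see that both operators have integral kernels in $y$ supported in $|y-y'|\le C\xi$. The difference of these kernels tends to zero uniformly. Schur's test proves \eqref{claim}.

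Now apply Step 2 to each $\psi_lX$ and sum the squares:
$$
\|X\|_\gamma\le C\|PX\|_\gamma+\big(C/H+o(1)\big)\|X\|_\gamma .
$$
Choosing $H$ large and then $\eps$ small proves \eqref{goal}.
\end{proof}
\end{lemma}

\subsubsection{The nonlinear estimate and the magnetic moment}\label{proof:close}

Consider the maximal subinterval of $[0,T/\eps]$, starting at $0$, on which the solution exists and $\|W\|_{H^m}\le\eps$ in fast variables. On it $\|W\|_{W^{1,\infty}}\le C\eps$, and \eqref{supp} confines the velocity supports to a fixed ball $|v|\le R_1$. Let $\Gamma$ be given by Lemma \ref{lem:energy}. Choose $\gamma'\in(\gamma_*,\gamma)$, and then $M\ge m$ so large that $\gamma'+m\Gamma/M\le\gamma$.

In fast variables, the $H^M$ norms of $W(0)$ and of the residual are at most $C\eps^{-3/2}e^{-a/\eps}$. The $y$-derivatives of $U^\app$ are $O(\eps)$. So Lemma \ref{lem:energy} gives
$$
\|W(\vt)\|_{H^M}\le C\eps^{-3/2}e^{\Gamma\vt-a/\eps}.
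$$
The nonlinear part of $g$ is bounded in $L^2$ by $C\eps\|W\|_{L^2}$. It can be absorbed in Lemma \ref{lem:linear}, applied with $\gamma'$. Hence
$$
\|W(\vt)\|_{L^2}\le C\eps^{-3/2}e^{\gamma'\vt-a/\eps}.
$$
Interpolation gives $\|W(\vt)\|_{H^m}\le C\eps^{-3/2}e^{\gamma\vt-a/\eps}$. Since $\gamma T<a$, this is smaller than $\eps/2$ for small $\eps$. By the continuation criterion, the subinterval is all of $[0,T/\eps]$. Returning to the variable $x$ costs a factor $\eps^{3/2-m}$, which proves \eqref{error}. The remaining statements follow from Theorem \ref{thm1}. \qed

\medskip
For Corollary \ref{cor}, define $\widehat\mu(t,x,V^\app(t,x,w))=\nu^\app(t,x,w)$. Since $\nu=\mu$ at leading order, $\widehat\mu=\mu+O(\eps)$. Along an exact characteristic write $v(t)=V^\app(t,x(t),w(t))$. By \eqref{error} and the bound on the residual of \eqref{ringV},
$$
\eps\frac{dw}{dt}=-\kappa\Lambda^\app\,e_3\times w+O\big(\eps^{-m}e^{(\gamma T-a)/\eps}\big).
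$$
So $|w|$ changes by an exponentially small amount, and $w(t)$ stays in $\mathbb B$. The bound on the residual of \eqref{ringnu} now gives $\frac d{dt}\widehat\mu=O(\eps^{-m-1}e^{(\gamma T-a)/\eps})$. \qed

\subsection{Proof of Theorem \ref{thm3}}\label{proof:thm3}

We work in fast variables. The determinant of \eqref{symbol} is holomorphic in $\lambda$ and continuous in $k$, so its zeros persist under small changes of $k$. Hence there is a growing mode $W_{10}\,e^{\lambda\vt+ik\cdot y}$ with
$$
\gamma_1:=\re\lambda>\max(\gamma,\gamma_*/2),\qquad k\in d^{-1}\mathbb Z^3\ \text{ for some }d\in\mathbb N .
$$
Its field part is non-zero. Multiplying by $i$ if necessary, we may assume that the field part of $\re(W_{10}e^{ik\cdot y})$ is non-zero. We work on the torus of side $2\pi d$. Let $|v|\le R$ contain the supports of the $\chi_s$.

\emph{Approximate solution.} Put $W_{01}=\overline{W_{10}}$ and, for $\vt\le0$,
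$$
U^a=U^\eq+\sum_{1\le j+l\le N}W_{jl}\;e^{(j\lambda+l\bar\lambda)\vt+i(j-l)k\cdot y}.
$$
For $j+l\ge2$, $W_{jl}$ must solve the linearized system with a source in the Vlasov equations that is quadratic in the earlier terms. Since $\re(j\lambda+l\bar\lambda)\ge2\gamma_1>\gamma_*$, we can integrate along characteristics and then invert the matrix \eqref{symbol}. The solution is unique, smooth and supported in $|v|\le R$. By uniqueness $W_{lj}=\overline{W_{jl}}$, so $U^a$ is real.

The state $U^a$ solves \eqref{Maxwell} exactly. It solves the Vlasov equations up to a residual that is a divergence in $v$ and is $O(e^{(N+1)\gamma_1\vt})$ with all derivatives. The defects in \eqref{Gauss} and the mean of $B^a-e_3$ are thus constant in time. They vanish, as one sees by letting $\vt\to-\infty$. Integrating the Vlasov equation along characteristics from $\vt=-\infty$ also gives
$$
f_s^a(\vt)\ge-Ce^{(N+1)\gamma_1\vt}.
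$$

\emph{Exact solution.} Let $\Gamma$ be the constant of Lemma \ref{lem:energy} for $R_1=R+2$ and $K_0=1+\max_s\|\nabla\chi_s\|_\infty$. It does not depend on $N$, and we fix $N$ with $(N+1)\gamma_1>\Gamma$. Let $\vt_0=-L/\gamma_1$. Let $\psi(v)\ge0$ be smooth, equal to one on $|v|\le R$ and supported in $|v|\le R+1$. At time $\vt_0$ take the fields of $U^a$ and
$$
f_s=f_s^a+C'n_s^\eq\,e^{(N+1)\gamma_1\vt_0}\,\psi .
$$
For $C'$ large this datum is non-negative. It satisfies \eqref{Gauss} because $\sum_sq_sn_s^\eq=0$. It is within $C_Me^{-L}$ of $U^\eq$ in $C^M$.

As long as its hypotheses hold, Lemma \ref{lem:energy} with $M=5$ gives
$$
\|U(\vt)-U^a(\vt)\|_{H^5}\le Ce^{(N+1)\gamma_1\vt},
$$
with $C$ independent of $L$. Then $|E|\le Ce^{\gamma_1\vt}$, so the speed of a particle changes by at most $Ce^{\gamma_1\vt}$. By continuity, the hypotheses hold on $[\vt_0,\vt_*]$ for any sufficiently negative $\vt_*$, independent of $L$. Choose such a $\vt_*$ with $e^{i\vt_*\im\lambda}=1$. Then
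$$
\|(\delta E,B-e_3)(\vt_*)\|_{L^2}\ge C^{-1}e^{\gamma_1\vt_*}-Ce^{2\gamma_1\vt_*},
$$
and we fix $\vt_*$ so that the right-hand side is positive. We require $L_0\ge\gamma_1|\vt_*|$.

\emph{Rescaling.} For $\eps=1/(dn)$, the function $U(\vt_0+t/\eps,x/\eps,v)$ solves \eqref{VM} on $\TT^3$. The $L^2(\TT^3)$ norms of its fields do not depend on $n$. With $t_\eps=\eps(\vt_*-\vt_0)\le\eps L/\gamma$ we obtain the two stated bounds.

Finally, the sum of the kinetic energy and $\frac12\|(\delta E,B)\|_{L^2}^2$ is conserved. It is within $Ce^{-L}$ of its value at $U^\eq$. Since $B-e_3$ has mean zero, the field energy at time $t_\eps$ exceeds that of $U^\eq$ by at least $\eta^2/2$. For $L_0$ large, the statement on the kinetic energy follows. \qed

\section{Conclusion}\label{sec:concl}

We have derived kinetic MHD from the collisionless Vlasov--Maxwell system in three dimensions, with a magnetic field that is self-consistent at leading order. The derivation has three parts:
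\begin{itemize}
\item The expansion in the gyro-radius exists to all orders, with coefficients of size $C^nn!$, and defines a solution up to an exponentially small residual.
\item Exact solutions follow it until kinetic instabilities have had time to amplify an exponentially small error.
\item This time is given by the local dispersion relation, and it is attained for unstable homogeneous plasmas.
\end{itemize}
Theorem \ref{thm3} and Lemma \ref{lem:whistler} also show that the firehose and mirror criteria are not sufficient for the validity of the model.

Several questions remain open. The interval $[0,T_0]$ is that of a local analytic existence theory, and we have not extended the result to the whole lifespan of a KMHD solution when $\gamma_*=0$. The joint limit $\eps,\delta\to0$ is obtained only under the condition of Remark \ref{rem:delta}. The particles are non-relativistic and their velocities are bounded, so untruncated Maxwellians are not covered. Finally, beyond the time $a/\gamma_*$ one would need a model that accounts for the saturation of the instabilities.

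\end{document}
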